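\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{tm}{Theorem}
\newtheorem{lemma}[tm]{Lemma}
\newtheorem{corollary}[tm]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Hf}{H^1_{\mathrm f}}
\newcommand{\cyc}{\chi_{\mathrm{cyc}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}

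\begin{document}

\title[Torsion points and central zeros]{Torsion points on elliptic curves and
central zeros of Rankin--Selberg $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that torsion points on elliptic curves force $L$-functions to vanish.
Let $N$ be $9$, $10$ or $12$, and let $f$ be a newform of weight~$3$ and
level~$N$ without complex multiplication. Then $L(E\times f,s)$ has a zero at its
centre of symmetry for $100\%$ of the elliptic curves $E$ over~$\Q$ with a rational
point of order~$N$. These $L$-functions are not self-dual, so no root number
accounts for the zeros. A twisted form of the result holds for curves with a
cyclic isogeny of degree $9$, $10$, $12$, $13$, $16$, $18$ or~$25$. Both follow
from a lower bound for Bloch--Kato Selmer groups that holds in every level, in
every weight above~$2$ and over number fields of every degree.
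\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be an elliptic curve over a number field~$K$. The two parts of the group
$E(K)$ are usually studied by quite different means. The free part is tied to
$L$-functions: for $K=\Q$, Kolyvagin \cite{kol} and Kato \cite{kato} have shown that
a point of infinite order makes $L(E,s)$ vanish at $s=1$. The torsion part is
studied through the modular curves $Y_1(N)$.

Write $\Phi(d)$ for the set of torsion groups of elliptic curves over fields of
degree~$d$. This set is finite by Merel's theorem \cite{merel}. It has been
determined by Mazur \cite{maz} for $d=1$, by Kamienny \cite{kam} and Kenku and
Momose \cite{km} for $d=2$, and in \cite{dehmz,dn,naj5,naj6} for $3\le d\le 6$.
Bruin and Najman \cite{bn} gave a criterion that excludes groups from $\Phi(d)$, or
from the corresponding list for a single field. In all of this work $L$-functions
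are used to show that quotients of modular Jacobians have rank~$0$. The
$L$-functions in question belong to the modular curve, and they do not depend
on~$E$.

In this paper we show that a torsion point also produces zeros of $L$-functions
attached to $E$ itself. Let $N\in\{9,10,12\}$, and let $f$ be a newform of
weight~$3$ and level~$N$ without complex multiplication (CM). We prove that
\begin{equation}
\label{eq:intro}
L(E\times f,2)=0
\end{equation}
for a set of density~$1$ of the curves $E$ over~$\Q$ with a rational point of
order~$N$. More precisely, there is a set of primes~$p$ of positive density such
that, for each of them, \eqref{eq:intro} fails for only finitely many of those
curves having good reduction at~$p$. Here $s=2$ is the central point. The
coefficients of $L(E\times f,s)$ are not real, so its functional equation gives no
reason for a zero there. We prove the same statement, with $f$ replaced by a twist,
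when the point of order~$N$ merely generates a subgroup defined over~$\Q$.

The proof attaches a Galois cohomology class to a point of $Y_1(N)$ and a cusp form
of level~$N$. The construction of this class is not new. For CM points it gives the
generalized Heegner classes of Bertolini, Darmon and Prasanna \cite{bdp}, whose
non-triviality has been studied by Burungale \cite{bur} and Lilienfeldt \cite{lil},
among others. Its Hodge-theoretic counterpart is the normal function of a cusp form
considered by Hain \cite{hain}. We use the class at points without CM. We show that
it is almost always non-zero by means of the open image theorem of Cadoret and
Tamagawa \cite{ct}, and we pass to $L$-values through the work of Kings, Loeffler and
Zerbes \cite{klz,lz} on Beilinson--Flach elements. Central zeros of Rankin--Selberg
convolutions that are forced by signs appear in \cite{roh}. Families of
non-self-dual twists of a fixed elliptic curve with a central zero were found by
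Fearnley, Kisilevsky and Kuwata \cite{fkk}; there the zeros come from points of
infinite order.

Two limitations should be stated. First, we do not obtain any new restriction on
$\Phi(d)$. In particular, we do not settle the main open question about these sets,
which is whether the orders of their members grow essentially linearly in~$d$ (see
\cite{ds}). Second, our finite exceptional sets come from theorems of Faltings and
are not effective, so we do not prove \eqref{eq:intro} for any curve named in
advance.

Section~\ref{sec:selmer} contains the construction of the classes and the bound for
Selmer groups (Theorem~\ref{thm:selmer}). Section~\ref{sec:L} contains the main
result on $L$-functions (Theorem~\ref{thm:L}). In Section~\ref{sec:levels} we deduce
the density statement (Theorem~\ref{thm:density}) and list the forms to which it
applies.

\section{Selmer groups over number fields}
\label{sec:selmer}

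\begin{notation}
We write $G_K$ for the absolute Galois group of a field~$K$, $\Hf(K,V)$ for the
Bloch--Kato Selmer group \cite{bk} of a $p$-adic representation~$V$, and
$\sigma_0(n)$ for the number of positive divisors of~$n$.

Let $f=\sum a_n(f)q^n$ be a newform of weight $k+2$. We denote its level, character
and coefficient field by $N_f$, $\varepsilon_f$ and~$F$. For a prime $\fp\mid p$
of~$F$, we let $M(f)$ be Deligne's representation of $G_\Q$ over~$F_\fp$. It is
normalized so that a geometric Frobenius element at $\ell\nmid pN_f$ has
characteristic polynomial
$$
X^2-a_\ell(f)X+\ell^{k+1}\varepsilon_f(\ell).
$$
\end{notation}

Fix $N\ge5$, $k\ge1$ and a prime~$p$. Let $Y=Y_1(N)$ be the curve over~$\Q$
classifying pairs $(E,P)$ with $P$ a point of order~$N$, and let $\cE\to Y$ be the
universal curve. We put
$$
\cL=\Sym^k V_p\cE,\qquad H=H^1_c(Y_{\Qb},\cL).
$$
The Hecke correspondences $T_\ell$ and the automorphisms
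$\langle a\rangle\colon(E,P)\mapsto(E,aP)$ act on $H$ by pull-back. If $f$ has weight
$k+2$ and $N_f\mid N$, let $H[f]$ be the subspace of $H\otimes F_\fp$ on which
$T_\ell$ and $\langle\ell\rangle$ act as $a_\ell(f)$ and $\varepsilon_f(\ell)$ for all
primes $\ell\nmid N$. By \cite{del} and the theory of newforms,
\begin{equation}
\label{eq:ES}
H[f]\simeq M(f)(k)^{\oplus\sigma_0(N/N_f)}.
\end{equation}
Moreover, the natural map
\begin{equation}
\label{eq:inj}
H[f]\longrightarrow H^1(Y_{\Qb},\cL)\otimes F_\fp
\end{equation}
is injective, because only Eisenstein eigenvalues occur in the kernel of
$H^1_c\to H^1$.

\begin{definition}
Let $K$ be a number field and let $x=(E,P)\in Y(K)$. Put
$R_x=H^1_c(Y_{\Qb}\setminus\{x\},\cL)$. Since $H^0_c(Y_{\Qb},\cL)=0$, excision gives
an exact sequence of representations of~$G_K$
\begin{equation}
\label{eq:ext}
0\longrightarrow\Sym^kV_pE\longrightarrow R_x\longrightarrow H\longrightarrow0.
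\end{equation}
Let $\varphi\in\Hom_{G_\Q}(M(f)(k),H[f])$. We extend scalars to $F_\fp$ in
\eqref{eq:ext} and pull back along~$\varphi$. The class of the resulting extension is
denoted by
$$
\kappa_x(\varphi)\in H^1(K,V_{f,E}),\qquad\text{where }
V_{f,E}=M(f)^*(-k)\otimes\Sym^kV_pE.
$$
It depends $F_\fp$-linearly on~$\varphi$.
\end{definition}

\begin{tm}
\label{thm:selmer}
Let $N\ge5$, $k\ge1$ and $d\ge1$, and let $p$ be a prime. There is a finite set
$\Sigma$ of closed points of $Y_1(N)$ with the following property. Let $K$ be a
number field of degree at most~$d$, and let $x=(E,P)\in Y_1(N)(K)$ be a point whose
image is not in~$\Sigma$. Then for every newform $f$ of weight $k+2$ and level
dividing~$N$, and every $\fp\mid p$, the map $\kappa_x$ is injective and takes values
in $\Hf(K,V_{f,E})$. In particular,
$$
\dim_{F_\fp}\Hf(K,V_{f,E})\ge\sigma_0(N/N_f).
$$
\end{tm}

The proof rests on two lemmas. The first deals with the local conditions, and the
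second describes how \eqref{eq:ext} varies with~$x$.

\begin{lemma}
\label{lem:local}
For all $x$ and $\varphi$, the class $\kappa_x(\varphi)$ lies in $\Hf(K,V_{f,E})$.
\end{lemma}

\begin{proof}
Write $V=V_{f,E}$, and let $v$ be a finite place of~$K$. The Weil--Deligne
representation of $M(f)$ at~$v$ is pure of weight $k+1$, in the sense of the
weight--monodromy conjecture. This is due to Deligne and Carayol \cite{car} for
$v\nmid p$ and to Saito \cite{sai} for $v\mid p$. That of $V_pE$ is pure of
weight~$-1$. Purity is preserved by tensor products, duals and direct summands, so
$V$ and $V^*(1)$ are both pure of weight~$-1$ at~$v$. For each of them, the Frobenius
eigenvalues on the kernel of the monodromy operator therefore have weight at
most~$-1$, and none is equal to~$1$.

Suppose $v\nmid p$. Then $H^0(K_v,V)=H^0(K_v,V^*(1))=0$. Local duality and the Euler
characteristic formula give $H^1(K_v,V)=0$, so there is nothing to check.

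Suppose $v\mid p$. Then the crystalline Frobenius fixes no non-zero vector of
$D_{\mathrm{cris}}(V^*(1))$, so $\Hf(K_v,V)=H^1_{\mathrm g}(K_v,V)$ by
\cite[\S3.8]{bk}. It thus suffices to show that $R_x$ is de Rham at~$v$. Let $Z$ be
the $k$-fold fibre power of $\cE$ over $Y_K\setminus\{x\}$. The Leray spectral
sequence of this abelian scheme degenerates, as one sees from the action of
multiplication by~$2$. Hence $R_x$ is a subquotient of
$H^{k+1}_c(Z_{\Qb},\Q_p(k))$. As $Z$ is smooth, this group is de Rham by \cite{bei}
and Poincar\'e duality.
\end{proof}

\begin{lemma}
\label{lem:family}
There is an exact sequence of lisse $\Q_p$-sheaves
$$
0\longrightarrow\cL\longrightarrow\cR\longrightarrow H\longrightarrow0
$$
on~$Y$, with $H$ geometrically constant, whose fibre at any point $x$ is
\eqref{eq:ext}. It has the following properties.
\begin{itemize}
\item[i)] For $h\in H$, the inverse image of $h$ in $\cR$ is an $\cL$-torsor on
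$Y_{\Qb}$. Its class is, up to sign, the image of $h$ in $H^1(Y_{\Qb},\cL)$.
\item[ii)] The Lie algebra $\mathfrak g$ of the geometric monodromy group of $\cR$
satisfies $[\mathfrak g,\mathfrak g]=\mathfrak g$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\pi_1,\pi_2\colon Y\times Y\to Y$ be the projections, let $\Delta$ be the
diagonal, and let $u$ be the inclusion of its complement. We apply $R\pi_{1!}$ to
$$
0\longrightarrow u_!u^*\pi_2^*\cL\longrightarrow\pi_2^*\cL
\longrightarrow\Delta_*\cL\longrightarrow0.
$$
This gives the required sequence, with $\cR=R^1\pi_{1!}(u_!u^*\pi_2^*\cL)$. The sheaf
$\cR$ is lisse, being an extension of lisse sheaves, and its fibres are as stated by
base change.

Assertion i) may be checked on $Y(\C)$. A class $h\in H$ is represented by an
$\cL$-torsor $\cT$ together with a trivialization near the cusps. Such an object has
no non-trivial automorphisms. A class in $R_x$ is represented by the same data
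together with a trivialization at~$x$. The elements of $R_x$ above~$h$ therefore
correspond bijectively to the points of the fibre~$\cT_x$. These bijections are
compatible with parallel transport in~$x$, so the inverse image of $h$ in $\cR$ is
identified with~$\cT$.

For ii), note that the geometric fundamental group acts trivially on~$H$, and acts on
$V_p\cE$ through an open subgroup of $\SL_2(\Z_p)$. We thus have an exact sequence
$$
0\longrightarrow\mathfrak u\longrightarrow\mathfrak g
\longrightarrow\mathfrak{sl}_2(\Q_p)\longrightarrow0,
$$
in which $\mathfrak u$ is an $\mathfrak{sl}_2$-submodule of $\Hom(H,\cL_x)$. So
$\mathfrak u$ is a direct sum of copies of $\Sym^k\Q_p^2$. Since $k\ge1$, we get
$[\mathfrak g,\mathfrak u]=\mathfrak u$. As $\mathfrak{sl}_2$ is perfect, ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:selmer}]
We use the following theorem of Cadoret and Tamagawa \cite[Theorem~1.1]{ct}. Let
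$\rho$ be a continuous $p$-adic representation of the fundamental group of a smooth,
geometrically connected curve over~$\Q$, and assume that the Lie algebra of the image
of the geometric fundamental group is perfect. Then, for all but finitely many closed
points of degree at most~$d$, the decomposition group has open image in the image
of~$\rho$. By Lemma~\ref{lem:family}~ii), this applies to the representation $\rho$
defined by~$\cR$. Let $\Sigma$ be the finite set of exceptions.

Let $x\in Y(K)$ have image outside~$\Sigma$, and suppose that $\kappa_x(\varphi)=0$.
Then $\varphi$ lifts to a $G_K$-equivariant map $M(f)(k)\to R_x\otimes F_\fp$. Assume
$\varphi\ne0$. As $M(f)$ is irreducible, $\varphi$ is injective, so the image $W$ of
the lift projects isomorphically onto the image of~$\varphi$.

The subspace $W$ is stable under $\rho(G_K)$, which is open in the image of~$\rho$.
It is therefore stable under an open subgroup $\Gamma$ of the geometric fundamental
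group. Since $\Gamma$ acts trivially on~$H$, it acts trivially on~$W$. Let
$Y'\to Y_{\Qb}$ be the finite \'etale cover defined by~$\Gamma$. By
Lemma~\ref{lem:family}~i), the image of $\varphi$ maps to zero in
$H^1(Y',\cL)\otimes F_\fp$. Pull-back to $Y'$ is injective on $H^1$, because its
composite with the trace is multiplication by the degree. This contradicts the
injectivity of \eqref{eq:inj}.

Hence $\kappa_x$ is injective. The remaining assertions follow from
Lemma~\ref{lem:local} and \eqref{eq:ES}.
\end{proof}

\section{Central zeros for elliptic curves over $\Q$}
\label{sec:L}

From now on $k=1$. Let $E$ be an elliptic curve over~$\Q$, let $g$ be the newform of
weight~$2$ attached to it \cite{bcdt}, and let $f$ be a newform of weight~$3$. We
write $L(E\times f,s)$ for the Rankin--Selberg $L$-function, that is, the
$L$-function of $M(f)\otimes M(g)$. It is entire, and its functional equation relates
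it to $L(E\times\bar f,4-s)$.

\begin{definition}
Let $C\subset E$ be a cyclic subgroup of order~$N$ defined over~$\Q$, and let
$\chi_C\colon G_\Q\to(\Z/N\Z)^\times$ give the Galois action on it. Let $f$ be a
newform of weight~$3$ and level dividing~$N$. Let $\eta$ be the Dirichlet character
whose value at almost every prime $\ell$ is the value of $\varepsilon_f\circ\chi_C$
at an arithmetic Frobenius element at~$\ell$. We write $f_C$ for the newform attached
to $f\otimes\eta^{-1}$.
\end{definition}

If $C$ is generated by a rational point, then $f_C=f$. Twisting $(E,C)$ by a
quadratic character multiplies $\eta$ by the same character, since
$\varepsilon_f(-1)=-1$. So if $j(E)\ne0,1728$, the function $L(E\times f_C,s)$ depends
only on $f$ and on the point of $Y_0(N)(\Q)$ defined by $(E,C)$.

\begin{tm}
\label{thm:L}
Let $f$ be a newform without CM, of weight~$3$ and level dividing $N\ge5$. There is a
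set $S$ of primes of positive density with the following property. For each $p\in S$
there is a finite set $J_p\subset\Q$ such that
$$
L(E\times f_C,2)=0
$$
whenever $E$ is an elliptic curve over~$\Q$ with good reduction at~$p$ and
$j(E)\notin J_p$, and $C\subset E$ is a cyclic subgroup of order~$N$ defined
over~$\Q$.
\end{tm}

The link between Selmer groups and $L$-values is the following special case of a
theorem of Loeffler and Zerbes \cite[Theorem~C and \S8]{lz}, which extends the results
of \cite{klz}.

\begin{tm}[Loeffler--Zerbes]
\label{thm:LZ}
Let $p\ge7$, and let $f$ and $g$ be newforms of weights $3$ and~$2$ and of levels
prime to~$p$, with coefficients embedded in~$\Q_p$. Let $T$ be a Galois-stable lattice
in $M(f)^*\otimes M(g)^*$, and put $G_\infty=G_{\Q(\mu_{p^\infty})}$. Assume the
following.
\begin{itemize}
\item[i)] The coefficient $a_p(f)$ is a $p$-adic unit.
\item[ii)] The Hecke polynomial of $g$ at~$p$ has distinct roots, and the restriction
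of $M(g)\otimes\Qb_p$ to $G_{\Q_p}$ is not a direct sum of two characters.
\item[iii)] The $G_\infty$-module $T/pT$ is absolutely irreducible, and some element
of $G_\infty$ acts on $T$ as~$-1$.
\item[iv)] For some $\tau\in G_\infty$, the module $T/(\tau-1)T$ is free of rank~$1$.
\end{itemize}
If $L(f\times g,2)\ne0$, then $\Hf(\Q,M(f)^*\otimes M(g)^*(-1))=0$.
\end{tm}

We make three comments on this formulation. By i), the Hecke polynomial of $f$ at~$p$
has distinct roots, and the unit root gives a non-critical $p$-stabilization. No Euler
factor at~$p$ vanishes, because a product of Hecke roots of $f$ and~$g$ has complex
absolute value $p^{3/2}$. Finally, \cite{lz} works with the imprimitive
Rankin--Selberg series. At a prime $\ell\mid N_fN_g$, both its local factor and that
of the primitive $L$-function have the form $\prod_i(1-\gamma_i\ell^{-s})^{-1}$ with
$|\gamma_i|\le\ell^{3/2}$. So one of the two functions vanishes at $s=2$ if and only
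if the other does.

The next two lemmas serve to verify the hypotheses for a fixed prime~$p$ while $E$
varies. The first follows the method of Ribet and Loeffler \cite{loe}.

\begin{lemma}
\label{lem:image}
Let $p\ge7$, and let $\rho_1,\rho_2\colon G_\Q\to\GL_2(\Z_p)$ be continuous
representations whose images contain $\SL_2(\Z_p)$. Assume that
$\det\rho_1=\varepsilon\cyc^2$ and $\det\rho_2=\cyc$, where $\cyc$ is the cyclotomic
character and $\varepsilon$ is an odd Dirichlet character of conductor prime to~$p$.
Then $T=\rho_1\otimes\rho_2$ satisfies conditions iii) and iv) of
Theorem~\ref{thm:LZ}.
\end{lemma}

\begin{proof}
Let $U$ be the image of $G_{\Q^{\mathrm{ab}}}$ under $\rho_1\times\rho_2$. The group
$\SL_2(\Z_p)$ is topologically perfect, so $U$ is a subgroup of $\SL_2(\Z_p)^2$ that
surjects onto both factors. By Goursat's lemma, its image $\bar U$ in
$\PSL_2(\F_p)^2$ is either the whole group or the graph of an automorphism.

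In the second case we may conjugate $\rho_2$ so that $\bar U$ is the diagonal, since
every automorphism of $\PSL_2(\F_p)$ comes from $\PGL_2(\F_p)$. The image of $G_\Q$ in
$\PGL_2(\F_p)^2$ normalizes~$\bar U$, and $\PSL_2(\F_p)$ has trivial centralizer in
$\PGL_2(\F_p)$. So this image is diagonal too. It follows that $\det\rho_1$ and
$\det\rho_2$ agree in $\F_p^\times/\F_p^{\times2}$. This is absurd, because on the
inertia group at~$p$ the first is trivial and the second is not.

Thus $\bar U=\PSL_2(\F_p)^2$, and \cite[Lemma~1.1.1]{loe} gives $U=\SL_2(\Z_p)^2$.
This implies iii); the element $(-1,1)$ acts as~$-1$.

Now choose $\tau_0\in G_\infty$ that inverts all roots of unity of order prime to~$p$.
Then $\det\rho_1(\tau_0)=-1$ and $\det\rho_2(\tau_0)=1$. Multiplying $\tau_0$ by a
suitable element of $G_{\Q^{\mathrm{ab}}}$, we obtain $\tau\in G_\infty$ with
$$
\rho_1(\tau)=\diag(2,-1/2),\qquad\rho_2(\tau)=\diag(1/2,2).
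$$
This element acts on $T$ diagonally, with entries $1$, $4$, $-1/4$ and~$-1$. As
$p\ge7$, only the first entry is congruent to~$1$ modulo~$p$. This proves iv).
\end{proof}

\begin{lemma}
\label{lem:primes}
Let $f$ be a newform of weight~$3$ without CM. Outside a set of density~$0$, every
prime $p$ that splits completely in~$F$ lies below a prime $\fp$ such that
$\fp\nmid a_p(f)$ and such that, in a suitable basis, the image of $G_\Q$ acting on
$M(f)^*$ lies between $\SL_2(\Z_p)$ and $\GL_2(\Z_p)$.
\end{lemma}

\begin{proof}
The condition on the image holds for all but finitely many $\fp$ of degree~$1$, by the
theorem of Momose and Ribet \cite{rib}; see also \cite[\S2.2]{loe}. It remains to show
that the primes $p$ dividing $a_p(f)$ in the ring of integers of~$F$ have density~$0$.

For such a prime, $a_p(f)/p$ is an integer of~$F$ all of whose conjugates have
absolute value at most~$2$. There are only finitely many such integers~$c$. Fix a
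prime $\lambda\mid\ell$ of~$F$ with $F_\lambda=\Q_\ell$ and $\ell$ large, and let
$G\subseteq\GL_2(\Z_\ell)$ be the image of $G_\Q$ acting on the $\lambda$-adic
representation $M(f)(1)$. Twisting does not change the commutator subgroup, so $G$
contains $\SL_2(\Z_\ell)$. On each coset of $\SL_2(\Z_\ell)$ the trace is a
non-constant polynomial function. The elements of trace~$c$ thus form a closed subset
of $G$ of Haar measure~$0$. By Chebotarev's theorem, the primes with $a_p(f)/p=c$ have
density~$0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:L}]
If $p$ is large, the modular curves attached to the Borel subgroups, the normalizers
of Cartan subgroups and the exceptional subgroups of $\GL_2(\F_p)$ all have genus at
least~$2$. By Faltings's theorem, only finitely many $j\in\Q$ then belong to curves
whose Galois image modulo~$p$ does not contain $\SL_2(\F_p)$.

Let $S$ consist of the primes provided by Lemma~\ref{lem:primes} that are large in
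this sense and exceed both $N$ and~$5$. This set has positive density. Fix $p\in S$
and a prime $\fp$ as in that lemma, so that $F_\fp=\Q_p$. Let $\Sigma$ be the set
given by Theorem~\ref{thm:selmer} for $k=1$ and $d=N$. We let $J_p$ consist of the
finitely many values of $j$ just mentioned, the rational CM $j$-invariants, and the
rational $j$-invariants of points of~$\Sigma$.

Let $(E,C)$ be as in the theorem, let $g$ be the newform of~$E$, and put
$$
V=M(f_C)^*(-1)\otimes V_pE=M(f_C)^*\otimes M(g)^*(-1).
$$
We first show that $\Hf(\Q,V)\ne0$. Choose a generator $P$ of~$C$, and put $K=\Q(P)$
and $x=(E,P)\in Y(K)$. Then $[K:\Q]\le N$, and the image of $x$ is not in~$\Sigma$.

Let $Y_C$ be the curve over~$\Q$ classifying elliptic curves $E'$ with an embedding
$\iota\colon C\to E'$. It carries a universal curve, and the inclusion of $C$ in~$E$
is a rational point $y$ on it. The map $\iota\mapsto\iota(P)$ identifies $Y_C$ with
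$Y$ over~$K$ and takes $y$ to~$x$. Under this identification, $\sigma\in G_\Q$ acts on
the points of $Y_C$ as $\langle\chi_C(\sigma)\rangle^{-1}\sigma$. It therefore acts on
the cohomology of $Y_C$ as $\langle\chi_C(\sigma)\rangle^*\sigma$, and on the subspace
$H[f]$ as $\varepsilon_f(\chi_C(\sigma))\sigma$.

Choose a non-zero $\varphi\in\Hom_{G_\Q}(M(f)(1),H[f])$. By the above, $\varphi$ is
also a $G_\Q$-equivariant map from
$$
M(f)(1)\otimes(\varepsilon_f\circ\chi_C)=M(f_C)(1)
$$
to the cohomology of~$Y_C$. We pull back the analogue of \eqref{eq:ext} for $(Y_C,y)$
along this map and obtain a class $\kappa\in H^1(\Q,V)$. The proof of
Lemma~\ref{lem:local} applies to $Y_C$ without change, so $\kappa\in\Hf(\Q,V)$. The
restriction of $\kappa$ to $G_K$ is $\kappa_x(\varphi)$, which is non-zero by
Theorem~\ref{thm:selmer}. Hence $\Hf(\Q,V)\ne0$.

Next we check the hypotheses of Theorem~\ref{thm:LZ} for the pair $(f_C,g)$. Since $E$
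has good reduction at~$p$ and $p\nmid N$, the character $\eta$ is unramified at~$p$.
So both levels are prime to~$p$. The coefficients of $f_C$ lie in~$F$, and
$a_p(f_C)=\eta(p)^{-1}a_p(f)$ is a unit. This gives i).

The Hecke roots of $g$ are distinct because $a_p(g)^2\ne4p$. If $E$ is supersingular
at~$p$, then $V_pE$ is an absolutely irreducible representation of $G_{\Q_p}$. If $E$
is ordinary at~$p$, then this representation splits only when $E$ has CM
\cite[Chapter~IV, A.2.4]{ser}, which we have excluded. This gives ii).

The Galois image on $E[p]$ contains $\SL_2(\F_p)$, so the image on $T_pE$ contains
$\SL_2(\Z_p)$ \cite[Chapter~IV, 3.4]{ser}. The image on $M(f_C)^*$ has the same
commutator subgroup as the image on $M(f)^*$, so it also contains $\SL_2(\Z_p)$. The
character $\varepsilon_f\eta^{-2}$ of $f_C$ is odd and has conductor prime to~$p$.
Lemma~\ref{lem:image} now gives iii) and iv).

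Since $\Hf(\Q,V)\ne0$, Theorem~\ref{thm:LZ} shows that $L(E\times f_C,2)=0$.
\end{proof}

\section{Results for the levels of genus zero}
\label{sec:levels}

Theorem~\ref{thm:L} has content when $Y_0(N)(\Q)$ is infinite. This happens exactly
when $X_0(N)$ has genus~$0$, that is, for $N\le10$ and $N=12$, $13$, $16$, $18$,
$25$. Whenever $X_0(N)$ or $X_1(N)$ has genus~$0$, we fix an isomorphism with
$\PP^1_\Q$ and measure densities by ordering the rational points by height.

\begin{tm}
\label{thm:density}
Let $f$ be a newform without CM, of weight~$3$ and level dividing~$N$.
\begin{itemize}
\item[i)] If $N\in\{9,10,12\}$, then $L(E\times f,2)=0$ for a set of points
$(E,P)\in Y_1(N)(\Q)$ of density~$1$.
\item[ii)] If $N\in\{9,10,12,13,16,18,25\}$, then $L(E\times f_C,2)=0$ for a set of
points $(E,C)\in Y_0(N)(\Q)$ of density~$1$.
\end{itemize}
In each case infinitely many different $L$-functions with a central zero arise, and
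those for which $E$ has no CM are not self-dual. Forms $f$ as above exist for each of
the seven levels.
\end{tm}

\begin{proof}
The rational points of $\PP^1$ that reduce to a given point of $\PP^1(\F_p)$ have
density $1/(p+1)$. We combine this fact with Theorem~\ref{thm:L}.

\subsection{Curves with a point of order $9$, $10$ or $12$}

Let $p\in S$ be large. If a point of $Y_1(N)(\Q)$ does not reduce to a cusp
modulo~$p$, the corresponding curve has good reduction at~$p$. By
Theorem~\ref{thm:L} with $C=\langle P\rangle$, we have $L(E\times f,2)=0$ for all but
finitely many such points. There are at most $10$ cusps, so the exceptions have upper
density at most $10/(p+1)$. Since $S$ is infinite, this proves i).

\subsection{Curves with a cyclic isogeny}

For large $p$, the zeros and poles of the function $j(j-1728)$ on $X_0(N)$ meet at
most $c$ residue classes modulo~$p$, where $c$ depends only on~$N$. At a rational
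point outside these classes, both $j$ and $j-1728$ are $p$-adic units. Some quadratic
twist of a pair $(E,C)$ representing the point then has good reduction at~$p$. Since
$L(E\times f_C,s)$ is unchanged by twisting, Theorem~\ref{thm:L} shows that the
exceptions have upper density at most $c/(p+1)$ for all large $p\in S$. This
proves ii).

\subsection{Properties of the $L$-functions}

Let $\ell$ be a large prime. The points reducing modulo~$\ell$ to a fixed rational
cusp have positive density, so some of them give a central zero. For these, $j(E)$ is
not integral at~$\ell$. Inertia at~$\ell$ then has infinite image on
$M(f_C)\otimes M(g)$, so $\ell$ divides the conductor of the $L$-function. As $\ell$
is arbitrary, infinitely many $L$-functions occur.

Now suppose that $E$ has no CM and that $L(E\times f_C,s)$ is self-dual. Then
$a_\ell(g)a_\ell(f_C)$ is real for almost all~$\ell$. Neither $g$ nor $f_C$ has CM, so
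this product is non-zero for a set of primes of density~$1$ \cite{ser2}. We also have
$$
\overline{a_\ell(f_C)}=\varepsilon_{f_C}(\ell)^{-1}a_\ell(f_C).
$$
Hence $\varepsilon_{f_C}(\ell)=1$ for a set of primes of density~$1$. This is
impossible, because $\varepsilon_{f_C}$ is odd.

\subsection{The forms without CM}

For $N\ge5$, the space $S_3(\Gamma_1(N))$ has dimension $2\gamma-2+\nu/2$, where
$\gamma$ is the genus of $X_1(N)$ and $\nu$ is its number of cusps. The space is zero
for $N\le6$ and has dimension~$1$ for $N=8$. This determines the first four rows of
the following table.
$$
\begin{array}{l|ccccccc}
N & 9 & 10 & 12 & 13 & 16 & 18 & 25\\ \hline
\gamma & 0 & 0 & 0 & 2 & 2 & 2 & 12\\
\nu & 8 & 8 & 10 & 12 & 14 & 16 & 28\\
\dim S_3(\Gamma_1(N)) & 2 & 2 & 3 & 8 & 9 & 10 & 36\\
\text{newforms of level }N & 2 & 2 & 3 & 8 & 7 & 6 & 36\\
\text{of which without CM} & 2 & 2 & 2 & 8 & 6 & 6 & 36
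\end{array}
$$
For the last row, recall that a CM newform has level $|D|\,\mathrm{Nm}(\mathfrak f)$,
where $D$ is the discriminant of the CM field and $\mathfrak f$ is the conductor of
the Hecke character. In weight~$3$, the finite part of this character is a primitive
character modulo~$\mathfrak f$ that sends every unit $u$ to $u^{-2}$. For the levels in
the table we must have $D\in\{-3,-4,-8\}$, so the class number is~$1$. The only
possibilities are $\mathfrak f=(2)$ with $D=-3$ or $D=-4$. They give one form of
level~$12$ and one of level~$16$.

\medbreak\noindent
All assertions of Theorem~\ref{thm:density} have now been proved.
\end{proof}

For example, let $f$ be either of the two newforms of weight~$3$ and level~$9$, and
consider Kubert's family \cite{kub} of curves with a point of order~$9$,
$$
E_t\colon y^2+(1-c)xy-by=x^3-bx^2,\qquad c=t^2(t-1),\quad b=c(t^2-t+1).
$$
Theorem~\ref{thm:density} says that $L(E_t\times f,2)=0$ for $100\%$ of the rational
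numbers~$t$.

\begin{thebibliography}{99}

\bibitem{bei}
A. Beilinson, \emph{$p$-adic periods and derived de Rham cohomology}, J. Amer. Math.
Soc. \textbf{25} (2012), 715--738.

\bibitem{bdp}
M. Bertolini, H. Darmon and K. Prasanna, \emph{Generalized Heegner cycles and $p$-adic
Rankin $L$-series}, Duke Math. J. \textbf{162} (2013), 1033--1148.

\bibitem{bk}
S. Bloch and K. Kato, \emph{$L$-functions and Tamagawa numbers of motives}, The
Grothendieck Festschrift I, Birkh\"auser, 1990, 333--400.

\bibitem{bcdt}
C. Breuil, B. Conrad, F. Diamond and R. Taylor, \emph{On the modularity of elliptic
curves over $\Q$: wild $3$-adic exercises}, J. Amer. Math. Soc. \textbf{14} (2001),
843--939.

\bibitem{bn}
P. Bruin and F. Najman, \emph{A criterion to rule out torsion groups for elliptic
curves over number fields}, Res. Number Theory \textbf{2} (2016).

\bibitem{bur}
A. Burungale, \emph{On the non-triviality of the $p$-adic Abel--Jacobi image of
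generalised Heegner cycles modulo $p$, I: modular curves}, arXiv:1410.0300.

\bibitem{ct}
A. Cadoret and A. Tamagawa, \emph{A uniform open image theorem for $\ell$-adic
representations, II}, Duke Math. J. \textbf{162} (2013), 2301--2344.

\bibitem{car}
H. Carayol, \emph{Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes
modulaires de Hilbert}, Ann. Sci. \'Ecole Norm. Sup. \textbf{19} (1986), 409--468.

\bibitem{del}
P. Deligne, \emph{Formes modulaires et repr\'esentations $\ell$-adiques}, S\'eminaire
Bourbaki 1968/69, expos\'e 355.

\bibitem{dehmz}
M. Derickx, A. Etropolski, M. van Hoeij, J. Morrow and D. Zureick-Brown,
\emph{Sporadic cubic torsion}, Algebra Number Theory \textbf{15} (2021), 1837--1864.

\bibitem{dn}
M. Derickx and F. Najman, \emph{Classification of torsion of elliptic curves over
quartic fields}, preprint, 2024.

\bibitem{ds}
M. Derickx and M. Stoll, \emph{Prime order torsion on elliptic curves over number
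fields. Part I: Asymptotics}, arXiv:2505.14109.

\bibitem{fkk}
J. Fearnley, H. Kisilevsky and M. Kuwata, \emph{Vanishing and non-vanishing Dirichlet
twists of $L$-functions of elliptic curves}, arXiv:0711.1771.

\bibitem{hain}
R. Hain, \emph{The Hodge--de Rham theory of modular groups}, Recent Advances in Hodge
Theory, London Math. Soc. Lecture Note Ser. 427, 2016, 422--514.

\bibitem{kam}
S. Kamienny, \emph{Torsion points on elliptic curves and $q$-coefficients of modular
forms}, Invent. Math. \textbf{109} (1992), 221--229.

\bibitem{kato}
K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms},
Ast\'erisque \textbf{295} (2004), 117--290.

\bibitem{km}
M. A. Kenku and F. Momose, \emph{Torsion points on elliptic curves defined over
quadratic fields}, Nagoya Math. J. \textbf{109} (1988), 125--149.

\bibitem{klz}
G. Kings, D. Loeffler and S. L. Zerbes, \emph{Rankin--Eisenstein classes and explicit
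reciprocity laws}, Camb. J. Math. \textbf{5} (2017), 1--122; with a corrigendum in
arXiv:1503.02888.

\bibitem{kol}
V. A. Kolyvagin, \emph{Euler systems}, The Grothendieck Festschrift II, Birkh\"auser,
1990, 435--483.

\bibitem{kub}
D. S. Kubert, \emph{Universal bounds on the torsion of elliptic curves}, Proc. London
Math. Soc. \textbf{33} (1976), 193--237.

\bibitem{lil}
D. Lilienfeldt, \emph{Heegner cycles in Griffiths groups of Kuga--Sato varieties},
arXiv:2107.06731.

\bibitem{loe}
D. Loeffler, \emph{Images of adelic Galois representations for modular forms}, Glasg.
Math. J. \textbf{59} (2017), 11--25; arXiv:1411.1789.

\bibitem{lz}
D. Loeffler and S. L. Zerbes, \emph{Rankin--Eisenstein classes in Coleman families},
Res. Math. Sci. \textbf{3} (2016); arXiv:1506.06703.

\bibitem{maz}
B. Mazur, \emph{Modular curves and the Eisenstein ideal}, Publ. Math. IH\'ES
\textbf{47} (1977), 33--186.

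\bibitem{merel}
L. Merel, \emph{Bornes pour la torsion des courbes elliptiques sur les corps de
nombres}, Invent. Math. \textbf{124} (1996), 437--449.

\bibitem{naj5}
F. Najman, \emph{Classification of torsion of elliptic curves over quintic fields},
arXiv:2609.12846.

\bibitem{naj6}
F. Najman, \emph{Classification of torsion of elliptic curves over sextic fields},
arXiv:2611.03933.

\bibitem{rib}
K. Ribet, \emph{On $\ell$-adic representations attached to modular forms II}, Glasgow
Math. J. \textbf{27} (1985), 185--194.

\bibitem{roh}
D. Rohrlich, \emph{The vanishing of certain Rankin--Selberg convolutions}, Automorphic
Forms and Analytic Number Theory (Montreal, 1989), Univ. Montr\'eal, 1990, 123--133.

\bibitem{sai}
T. Saito, \emph{Modular forms and $p$-adic Hodge theory}, Invent. Math. \textbf{129}
(1997), 607--620.

\bibitem{ser}
J.-P. Serre, Abelian $\ell$-adic Representations and Elliptic Curves, Benjamin, 1968.

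\bibitem{ser2}
J.-P. Serre, \emph{Quelques applications du th\'eor\`eme de densit\'e de Chebotarev},
Publ. Math. IH\'ES \textbf{54} (1981), 123--201.

\end{thebibliography}
\end{document}
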